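\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\move}{\mathsf{move}}
\newcommand{\ball}{\mathsf{ball}}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\mass}{\mathsf{mass}}
\newcommand{\res}{\mathsf{res}}
\newcommand{\Big@}{}
\newcommand{\Lg}{\mathbb L}

\title{A Constant-Factor Approximation for Capacitated $k$-Median\\ with Arbitrary Capacities}
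\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the capacitated $k$-median problem in general metric spaces, with hard and non-uniform capacities. The best ratio known in polynomial time has been $O(\log k)$. All constant ratios so far exceed the capacities, open more than $k$ centers, or take time exponential in $k$.

We give a randomized polynomial-time $O(1)$-approximation algorithm that opens at most $k$ centers and respects every capacity. One of its ingredients is an algorithm that recovers an integer vector from a perturbed copy, in the transportation norm of an arbitrary metric, with only a constant-factor loss.
\end{abstract}

\section{Introduction}

In capacitated $k$-median, each candidate center can serve a limited number of clients. We must open at most $k$ centers and assign the clients to them so as to minimize the total distance. Constant-factor approximations have long been known if the capacities are dropped~\cite{CGTS}, or if the bound $k$ is replaced by opening costs~\cite{PTW,MP,ASS}. With both constraints the best ratio is $O(\log k)$, which comes from tree embeddings~\cite{CCGG,ABMMW}, while the known hardness is the factor $1+2/e$ inherited from the uncapacitated problem~\cite{JMS}. Whether a constant is achievable is the central question about the problem; see~\cite{DL26,CMD} for recent accounts.

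Most work on this question relaxes a constraint. Early algorithms exceed the capacities by a constant factor~\cite{CGTS,CR}. Stronger linear programs later gave ratios depending only on $\eps$, using either $(1+\eps)k$ centers~\cite{Li15,Li16} or capacities enlarged by a factor $1+\eps$~\cite{BRU,DeL}. For hard non-uniform capacities, Dai and Li~\cite{DL26} obtain the ratio $O(\eps^{-5})$ with $(1+\eps)k$ centers.

A second line of work keeps both constraints and gives up generality or polynomial time. For uniform capacities there are approximation schemes in the plane and, in quasi-polynomial time, in doubling metrics~\cite{CA20}. In general metrics, Adamczyk et al.~\cite{ABMMW} gave a $(7+\eps)$-approximation in time fixed-parameter tractable in $k$. Cohen-Addad and Li~\cite{CL} improved the ratio to $3+\eps$, in time $(k/\eps)^{O(k)}n^{O(1)}$. Their algorithm guesses the approximate position of every optimal center and then takes a center of large capacity near each position. We show that positions that are accurate enough on average can be computed instead of guessed.

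\subsection{Our Results}

\begin{theorem}\label{thm:main}
There is a randomized polynomial-time algorithm that, given a capacitated $k$-median instance in a general metric with arbitrary hard capacities, opens at most $k$ centers, respects all capacities, and has cost $O(\opt)$ w.h.p.
\end{theorem}

The theorem also covers soft capacities, by making copies of the centers. The constant is large and we have not tried to optimize it. Randomness is used only to solve exact matching problems. Our arguments use that the cost is linear in the distances, and we claim nothing about $k$-means.

The guessing step is replaced by the next theorem. Here $\|\cdot\|_\tau$ is the transportation norm in which a unit of mass may also be discarded at cost $\tau$. A vector is $(\eta,r)$-\emph{light} if its absolute values sum to at most $\eta$ on every ball of radius $r$.

\begin{theorem}\label{thm:decode}
There are a constant $\eta\in(0,1/2)$ and a deterministic polynomial-time algorithm that, given a finite metric space $(V,\theta)$, a number $\tau>0$ and $\rho\in\mathbb Q^V$, outputs $y\in\Z^V$ such that
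\[ \|y-y^*\|_\tau = O\big(\|\rho-y^*-\xi^*\|_\tau+\tau\big) \]
for every $y^*\in\Z^V$ and every $(\eta,3\tau)$-light vector $\xi^*$.
\end{theorem}

The light part $\xi^*$ is not charged at all, however large its total mass. In our application $y^*$ indicates the optimal centers, $\rho$ is the demand measured in units of a local capacity, and $\xi^*$ is capacity that the optimum wastes.

We use several existing techniques. Closing centers greedily was used for uniform capacities in~\cite{AGGN,CMD}. Stability under the removal of a center appears, without capacities, in~\cite{ABS,CGLSS}. Section~\ref{sec:pseudo} cuts balls of random radius as in~\cite{CKR}. Section~\ref{sec:decode} uses the round-or-cut method~\cite{CFLP,ASS,Li15}, with region and moat growing in the spirit of~\cite{LR,GW}. The pivot moves of Section~\ref{sec:local} and their analysis on a forest are due to P\'al, Tardos and Wexler~\cite{PTW} and Mahdian and P\'al~\cite{MP}. We combine them with a matching term like that of mobile facility location~\cite{AFS}.

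\subsection{Preliminaries}

\begin{definition}
An instance consists of \emph{clients} $C\neq\emptyset$, \emph{centers} $\F$ with integer \emph{capacities} $u_i\ge1$, a metric $d$ on $C\cup\F$, and an integer $k$. A \emph{solution} is a set $T\subseteq\F$ together with an assignment $\mu:C\to T$ whose \emph{loads} $\ell_i=|\mu^{-1}(i)|$ satisfy $\ell_i\le u_i$. Its cost is $\cost(T)=\sum_c d(c,\mu(c))$, and $\opt$ is the least cost of a solution with $|T|\le k$.
\end{definition}

Let $n=|C|+|\F|$. We assume that the instance is feasible, $k\le|\F|$ and $u_i\le|C|$, and we fix an optimal solution $S^*$ with exactly $k$ centers. Adding a tiny amount to every distance between distinct points changes all costs equally, so we assume these distances are positive. All hidden constants are absolute, balls are closed, and $w(U)=\sum_{v\in U}w(v)$.

\begin{definition}
For a finite metric space $(V,\theta)$, $r>0$ and $w\in\R^V$, let $\|w\|_r$ be the maximum of $\langle\psi,w\rangle$ over all $1$-Lipschitz $\psi:V\to[-r,r]$. Let $\|w\|_r^+$ be the same maximum over $\psi:V\to[0,r]$.
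\end{definition}

By flow duality, $\|w\|_r$ is the least cost of cancelling $w$, when moving positive mass onto negative mass costs the distance per unit and discarding mass costs $r$ per unit. For $\|w\|^+_r$, negative mass is discarded for free. If $w$ is integral, some optimal plan is integral. Both quantities are subadditive and nondecreasing in $r$, and $\|w\|_r^+$ is nondecreasing in $w$. Splitting $\psi$ by sign, and replacing $\psi$ by $r-\psi$, gives
\begin{equation}\label{eq:norms}
\|w\|_r^+\le\|w\|_r\le\|w\|_r^++\|-w\|_r^+,\qquad \|-w\|_r^+=\|w\|_r^+-r\,w(V).
\end{equation}
The following lemma, proved in Appendix~\ref{app:light}, says that a light vector cannot cancel an integer one.

\begin{lemma}\label{lem:light}
If $w\in\Z^V$ and $\xi$ is $(1/2,3r)$-light, then $\|w\|_r^+\le2\|w-\xi\|_r^+$. Consequently $\|w\|_r\le4\|w-\xi\|_r$ and $\|\xi\|_r\le5\|w-\xi\|_r$.
\end{lemma}

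We use the exact matching algorithm in the following form, obtained by encoding two weights as one.

\begin{fact}[\cite{MVV}]\label{fact:exact}
Suppose each edge of a bipartite multigraph has two polynomially bounded nonnegative integer weights. Among the perfect matchings whose second weight has a prescribed total, one of minimum first weight can be found in randomized polynomial time.
\end{fact}

The failure probability can be made exponentially small and we make polynomially many calls. We therefore assume that all calls succeed.

\section{The Algorithm -- Proof of Theorem~\ref{thm:main}}

The algorithm repeatedly turns a solution of cost $E$ into one of cost $O(\opt)+E/3$. It first measures how many centers can be closed for a total price of $E$. If fewer than $N$ can, it finds a solution of cost $O(\opt)$ with $O(N)$ extra centers, and then closes the extra centers.

For a solution $T$ and a set $T'\subseteq\F$, let $\move(T,T')$ be the least cost of assigning the clients to $T'$, within capacities, after each client has been placed at its center in $T$. If $T'$ is a solution, then $\move(T,T')\le\cost(T)+\cost(T')$.

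\begin{definition}
A \emph{closing step} on $T$ chooses a center $p\in T$. It \emph{swaps} some other centers $i\in T$ for distinct centers $j\notin T$ with $u_j\ge\ell_i$, moving all clients of $i$ to $j$ at price $\ell_i\,d(i,j)$. It then closes $p$ and moves each client of $p$ to an open center $j$ with free capacity, at price $d(p,j)$. Centers declared \emph{pinned} may be neither closed nor swapped.
\end{definition}

A closing step removes one center and raises the cost by at most its total price. The next lemma is proved in Appendix~\ref{app:close}.

\begin{lemma}\label{lem:close}
In randomized polynomial time one can find a closing step on $T$ whose price is at most $12\,\move(T,T')/(|T|-|T'|)$ for every $T'$ with $|T'|<|T|$ that contains the pinned centers. (The price is $\infty$ if there is no step.)
\end{lemma}

All closing steps below are found by this lemma, with no pinned centers unless stated. Call a solution $S$ \emph{$\lambda$-stable} if $\move(S,T')>\lambda$ whenever $|T'|<|S|$. Our main technical result is the following.

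\begin{theorem}\label{thm:pseudo}
Suppose we are given $E\ge\opt$, an integer $N\ge1$, and an $\frac{E}{12N}$-stable solution $S$ with $k-N<|S|\le k$ and $\cost(S)\le2E$. In randomized polynomial time we can compute a list of solutions, one of which has at most $k+O(N)$ centers and cost $O(\opt)$.
\end{theorem}

\begin{algorithm}[h]
\caption{Improve$(S_0)$, for a solution $S_0$ with $k$ centers and cost $E$}\label{alg}
\begin{algorithmic}[1]
\State apply closing steps $S_0\to S_1\to\cdots$, with prices $\pi_1,\pi_2,\ldots$
\State $N\gets$ the first index with $\pi_1+\cdots+\pi_N>E$
\State $S\gets S_{t-1}$ for some $t\le N$ with $\pi_t>E/N$
\For{each solution $T$ on the list of Theorem~\ref{thm:pseudo}}
  \State apply closing steps to $T$ until $|T|\le k$
\EndFor
\State \Return the cheapest result, padded to $k$ centers
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
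Consider Algorithm~\ref{alg}. Both $S$ and $S_{N-1}$ have cost at most $2E$, and $S$ is $\frac E{12N}$-stable by Lemma~\ref{lem:close}. So Theorem~\ref{thm:pseudo} applies. We follow the solution that it promises.

When this solution has $k+D$ centers, $D\ge1$, and cost $z$, compare it with $S^*$ and with $S_{N-1}$, which has $k-N+1$ centers. By Lemma~\ref{lem:close}, the next step has price at most
\[ \min\big\{12(z+\opt)/D,\ 12(z+2E)/N\big\}. \]
The steps with $N/100<D\le O(N)$ multiply $z+\opt$ by at most $\prod_D(1+12/D)=O(1)$. At most $N/100$ steps remain, and together they multiply $z+2E$ by at most $e^{0.12}<1.13$. The final cost is thus at most $O(\opt)+E/3$.

We start from the $k$ centers of largest capacity. Since $\log(E/\opt)$ is polynomial in the input size, polynomially many rounds bring the cost down to $O(\opt)$.
\end{proof}

\section{Few Extra Centers -- Proof of Theorem~\ref{thm:pseudo}}\label{sec:pseudo}

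Scale $d$ so that $E=12000N$. Then $S$ is $1000$-stable, and $\cost(S)$ and $\opt$ are $O(N)$. Let $\eta$ be the constant of Theorem~\ref{thm:decode}.

At a high level, we use $S$ to put a price $\phi(v)$ on a unit of capacity at $v$, measured in centers. Every solution then equals a known vector $\rho$, plus a nonnegative \emph{defect}, plus an error bounded by its cost. Where the defect is light, Theorem~\ref{thm:decode} locates the optimal centers. The places where it is not light are enclosed in \emph{cells}. Stability shows that $S$ already has essentially the right number of centers in each cell.

\subsection{Prices and defects}

\begin{lemma}\label{lem:price}
In polynomial time we can compute a $1$-Lipschitz function $\phi\ge0$ and disjoint \emph{pairs} $(i,j)\in S\times(\F\setminus S)$ such that:
\begin{enumerate}
\item[(a)] every pair $(i,j)$ satisfies $1/u_j\le\phi(j)=\phi(i)-d(i,j)$ and $\phi(i)\le1/u_i$;
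\item[(b)] $\phi(i)u_i\ge1$ for unpaired $i\in S$, and $\phi(j)u_j\le1$ for unpaired $j\notin S$;
\item[(c)] $\phi(j)u_j<2$ for all $j\notin S$;
\item[(d)] if $\phi(p)>0$, then $u_i\,(\phi(p)+d(i,p))\le1$ for some $i\in S$.
\end{enumerate}
\end{lemma}
\begin{proof}
The pairs form a maximum-weight matching for the weights $w_{ij}=1/u_i-1/u_j-d(i,j)$. Let $\alpha,\beta\ge0$ be an optimal dual solution with $\sum_j\beta_j$ smallest. Thus $\alpha_i+\beta_j\ge w_{ij}$, with equality on pairs, and the duals vanish on unpaired centers. Put
\[ \phi(v)=\max\Big\{0,\ \max_{i\in S}\big(1/u_i-\alpha_i-d(i,v)\big)\Big\}. \]
This gives (d). It also gives $\phi(i)\ge1/u_i-\alpha_i$ and $\phi(j)\le1/u_j+\beta_j$, hence (b). For a pair,
\[ \phi(i)\ge1/u_i-\alpha_i=1/u_j+\beta_j+d(i,j)\ge\phi(j)+d(i,j)\ge\phi(i), \]
so equality holds throughout and (a) follows.

Suppose $\phi(j)u_j\ge2$ for some $j\notin S$. Then $\beta_j>0$ and $j$ is paired with some $i$. The constraint of $j$ with some $i'\ne i$ is also tight, since otherwise we could lower $\beta_j$ and raise $\alpha_i$. Both $h=i$ and $h=i'$ therefore satisfy $u_h(\phi(j)+d(h,j))\le1$. So $u_h\le u_j/2$, and the clients of both can move to $j$ at total cost at most $2$. This contradicts stability.
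\end{proof}

For a solution $T$ with loads $\ell$ (zero outside $T$), define the \emph{defect} of a center $i$, and the vector $\rho$, by
\[ \Delta_T(i)=\one_T(i)-\phi(i)\ell_i+(\phi(i)u_i-1)^+,\qquad \rho=\sum_{c\in C}\phi(c)\one_c-\sum_{i\in\F}(\phi(i)u_i-1)^+\one_i . \]
Clients have defect zero. Then $\Delta_T\ge0$, and
\begin{equation}\label{eq:identity}
\one_T-\Delta_T-\rho=\sum_{c\in C}\big(\phi(\mu(c))\one_{\mu(c)}-\phi(c)\one_c\big).
\end{equation}
The defect of $S$ can be turned into free capacity. A \emph{group} is a pair or an unpaired center of $S$.

\begin{lemma}\label{lem:absorb}
Let $U\subseteq\ball(p,R)$ with $R>0$ and $\phi\le R$ on $U$, and let $a\le\Delta_S(U)/R$ be a nonnegative integer. After swapping some pairs that meet $U$, the groups meeting $U$ can take $a$ additional clients located at $p$. The total moving cost is at most $1+3aR$.
\end{lemma}
\begin{proof}
The \emph{spare} of an unpaired $i\in S$ is $u_i-\ell_i$, and its defect is $\phi(i)$ times its spare. The spare of a pair $(i,j)$ is $u_j-\ell_i$, available after the swap. Its defects are $\phi(i)\cdot(1/\phi(i)-\ell_i)$ and $\phi(j)\cdot(u_j-1/\phi(j))$, where the two second factors are nonnegative and sum to at most the spare. Other centers have no defect. So the groups meeting $U$ have total spare at least $a$.

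Select groups until the spare reaches $a$. A swap costs $\ell_i\,d(i,j)\le(u_j-u_i)/u_j$. This is at most $1$, and at most $\phi(j)\le R$ times the spare. So the swaps cost at most $aR+1$. Since $d(i,j)\le\phi(i)$, all the spare is within distance $2R$ of $p$.
\end{proof}

\begin{lemma}\label{lem:bounded}
If $\phi(p)>0$ and $0\le b\le200$, then $\Delta_S(\ball(p,b\,\phi(p)))\le b+3$.
\end{lemma}
\begin{proof}
Take $i$ from Lemma~\ref{lem:price}(d). Then $\phi(i)u_i\le1$, so by (c) the group of $i$ has defect at most $2$. If the lemma fails, the rest $U$ of the ball has defect at least $b+1$. Close $i$, move its clients to $p$ at cost at most $1$, and apply Lemma~\ref{lem:absorb} with $R=(b+1)\phi(p)$ and $a=\ell_i\le1/\phi(p)$. The total cost is below $1000$, contradicting stability.
\end{proof}

\subsection{Cells}

Let $U_v=\ball(v,\phi(v)/4)$, and call $v$ \emph{heavy} if $\Delta_S(U_v)>\eta$. A point with $\phi=0$ has no defect, so heavy points have $\phi>0$. Choose a maximal set of heavy points with disjoint balls $U_v$, and call them \emph{sites}. Each heavy $v$ has a site $q$ with $d(v,q)\le(\phi(v)+\phi(q))/4$, and hence with
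\begin{equation}\label{eq:site}
d(v,q)\le\tfrac23\min\{\phi(v),\phi(q)\}.
\end{equation}

Fix a site $p$. A site $q$ is \emph{far} if $d(p,q)\ge100\phi(p)$. A far site is \emph{good} if no pair has one end in $U_q$ and the other in $\ball(p,d(p,q)/10)$. Let $R(p)$ be the distance from $p$ to the nearest good site, or $100(\phi(p)+\max d)$ if there is none. Note that $\phi\le0.11R(p)$ on $\ball(p,R(p)/10)$.

\begin{claim}\label{clm:few}
At most $M:=129/\eta+1$ sites are at distance less than $R(p)$ from $p$.
\end{claim}
\begin{proof}
If $q$ is not far, then $U_q\subseteq\ball(p,126\phi(p))$. By Lemma~\ref{lem:bounded} there are at most $129/\eta$ such sites. It remains to show that at most one far site is not good.

Let $q$ be such a site, $D=d(p,q)$, and $(i,j)$ an offending pair. The points of $U_q$ are at distance between $0.74D$ and $1.26D$ from $p$, so $\phi(i)\ge d(i,j)\ge0.64D$. As $\phi\le0.11D$ on $\ball(p,D/10)$, it is $j$ that lies in this ball, and $i\in U_q$. Hence $u_i\le2/D$ and $u_j\ge9/D$. A second such site, at distance $D'\ge D$, gives $i'\in S\setminus\{i\}$ with $u_{i'}\le2/D'$ and $d(i',j)\le1.4D'$. Moving the clients of $i$ and $i'$ to $j$ then costs at most $4$, contradicting stability.
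\end{proof}

Order the sites by decreasing $R(p)$ and let $t\in[1/20,1/10]$. Each point joins the \emph{cell} of the first site $p$ within distance $tR(p)$ of it. The remaining points form the \emph{sea}. Cells and the sea are called \emph{parts}. Write $R(P)=R(p)$ for the cell $P$ of $p$, and $R(P)=0$ for the sea. Let $h_P$ be the total of $\Delta_S$ over the heavy points of $P$. By~\eqref{eq:site} the sea has no heavy point, and the heavy points of a cell lie in at most $M$ balls $\ball(q,\phi(q))$. So $h_P\le4M$ by Lemma~\ref{lem:bounded}.

In a solution $T$, a client $c$ is \emph{separated} if $c$ and $\mu(c)$ lie in different parts $P,P'$. Its \emph{charge} is then $d(c,\mu(c))+R(P)+R(P')$, and otherwise it is $d(c,\mu(c))$. Let $\cost_P(T)$ be the total charge of the clients with $c\in P$ or $\mu(c)\in P$. Put $c_P^*=\cost_P(S^*)$ and $c_P=\cost_P(S)+c_P^*$.

\begin{claim}\label{clm:cut}
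For some $t$ we have $\sum_Pc_P^*=O(\opt)$ and $\sum_Pc_P=O(N)$.
\end{claim}
\begin{proof}
A point lies in $\ball(p,R(p)/10)$ for at most $M$ sites $p$, by Claim~\ref{clm:few} applied to the first of them. Suppose $c$ is separated, and let $p$ be the first site whose cell contains $c$ or $\mu(c)$. Then $\ball(p,tR(p))$ contains exactly one of the two points, and the extra charge is at most $2R(p)$. For uniformly random $t$ this has probability at most $20\,d(c,\mu(c))/R(p)$, for each of at most $2M$ sites. So the expected charge is $O(d(c,\mu(c)))$. Apply Markov's inequality to $S$ and $S^*$.
\end{proof}

The algorithm tries all the polynomially many partitions that arise. We fix one that satisfies Claim~\ref{clm:cut}.

\begin{lemma}\label{lem:count}
If $P$ is a cell and $c_P\le\eta/2$, then $|S\cap P|\le|S^*\cap P|$.
\end{lemma}
\begin{proof}
If some site has no good site, then one cell is the whole space, and $|S|\le k$ suffices. Otherwise let $p$ be the site of $P$ and $q$ its nearest good site. Suppose the lemma fails, and replace $S\cap P$ by $S^*\cap P$.

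Consider the clients that $S$ serves in $P$. Those separated in neither solution move to their centers in $S^*$, at total cost at most $c_P$. The others number at most $c_P/R(p)\le\eta/(2R(p))$. Move them to $p$, and apply Lemma~\ref{lem:absorb} with $U=U_q$ and $R=2R(p)$. As $q$ is good, the groups used are disjoint from $P$. We have removed a center at moving cost less than $1000$, contradicting stability.
\end{proof}

\subsection{Locating the optimal centers}

For $v\ne v'$ let
\[ \theta(v,v')=\frac{d(v,v')}{d(v,v')+\phi(v)+\phi(v')}. \]
This is a metric. Indeed, if $a=d(v,z)$ and $b=d(z,v')$, then $\theta(v,v')\le(a+b)/(a+b+\phi(v)+\phi(v'))$, and this denominator is at least those of $\theta(v,z)$ and $\theta(z,v')$ because $\phi$ is $1$-Lipschitz. Norms and lightness in this section refer to $\theta$ on the part at hand.

The Lipschitz property also shows that $\theta(v,v')\le1/10$ implies $v'\in U_v$, and that $\theta(v,v')\le1/4$ implies $d(v,v')\le\phi(v)$ and so $d(v,v')\le4\phi(v)\theta(v,v')$. Let $\Lg$ be the set of \emph{large} centers, those with $\phi(i)u_i>2$. Then
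\begin{equation}\label{eq:mobile}
u_i\,d(i,j)\le8\,\theta(i,j)\qquad\text{whenever } \theta(i,j)\le1/4
\end{equation}
holds for all $i,j\notin\Lg$. Put $\tau_0=1/2000$, $w=\one_S-\one_{S^*}$ and $e_P=c_P+|w(P)|$.

\begin{lemma}\label{lem:anchor}
We have $\sum_Pe_P=O(N)$, and each part $P$ contains $O(e_P+1)$ centers of $\Lg\setminus S^*$. Given $P$ and $\tau\le\tau_0$, we can compute in polynomial time a set $A_P\subseteq(\F\cap P)\setminus\Lg$ with
\[ \big\|\one_{A_P}-\one_{(S^*\cap P)\setminus\Lg}\big\|_\tau=O\big(c_P^*+\tau(e_P+1)\big). \]
\end{lemma}
\begin{proof}
Restrict all vectors to $P$ and let $r=1/60$. In~\eqref{eq:identity}, the term of a client that is not separated has norm at most $2d(c,\mu(c))$. For a separated client, both $\phi(c)$ and $\phi(\mu(c))$ are at most its charge. Hence
\begin{equation}\label{eq:local}
\|\one_T-\Delta_T-\rho\|_r=O(\cost_P(T)),\qquad\text{and so}\qquad \|w-\Delta_S+\Delta_{S^*}\|_r=O(c_P).
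\end{equation}
Let $\xi$ be the restriction of $\Delta_S$ to points that are not heavy. It is $(\eta,1/20)$-light. Since $\Delta_{S^*}\ge0$, we get $\|w-\xi\|_r^+=O(c_P+h_P)$, and Lemma~\ref{lem:light} gives
\[ r\,w(P)\le\|w\|_r^+=O(c_P+h_P). \]
For the sea $h_P=0$. For a cell, either $w(P)\le0$ by Lemma~\ref{lem:count}, or $c_P>\eta/2$ and so $h_P=O(c_P)$. In all cases $w(P)\le O(c_P)$. As $\sum_Pw(P)=|S|-k>-N$, it follows that $\sum_P|w(P)|=O(N)$. This proves the first statement.

By~\eqref{eq:norms}, $\|-w\|_r^+=O(e_P+1)$, and so $\|\Delta_{S^*}-\xi\|_r^+=O(e_P+1)$ by~\eqref{eq:local}. An optimal plan for this quantity splits $\Delta_{S^*}$ into a discarded part $\zeta$ of total $O(e_P+1)$ and a part $\xi^*$ that is moved onto $\xi$ over distances at most $r$. Thus $\xi^*$ is $(\eta,1/30)$-light. Each $i\in\Lg\setminus S^*$ has $\Delta_{S^*}(i)>1$ and hence $\zeta(i)\ge1/2$. This proves the second statement.

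Finally, let $y^*=\one_{S^*\setminus\Lg}$. By~\eqref{eq:local}, the vector $(\rho-\one_\Lg)-y^*+\xi^*$ differs from $-\zeta-\one_{\Lg\setminus S^*}$ by $O(c_P^*)$ in the norm $\|\cdot\|_\tau$. So Theorem~\ref{thm:decode}, applied to $\rho-\one_\Lg$, returns $y$ with $\|y-y^*\|_\tau=O(c_P^*+\tau(e_P+1))$. By a min-cost flow computation, find the subset $A_P$ of $(\F\cap P)\setminus\Lg$ whose indicator is closest to $y$. This at most doubles the error.
\end{proof}

The set $A_P$ has about the right positions, but its capacities may be too small. The following problem corrects them.

\begin{definition}
An \emph{anchored instance} has clients, \emph{movable} centers, and \emph{stations}, all in a space with distance $d$ (points may coincide). Each station has a list of \emph{options}, each a capacity together with a nonnegative fee. We are also given a metric $\theta$ on the movable centers that satisfies~\eqref{eq:mobile}, a set $A$ of movable centers (the \emph{anchor}), and $0<\tau\le\tau_0$. A solution opens a set $T$ of movable centers, picks one option per station, and assigns the clients within capacities. Its \emph{value} is
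\[ \Phi=\text{assignment cost}+\text{fees}+500\,\|\one_T-\one_A\|_\tau . \]
\end{definition}

\begin{theorem}\label{thm:local}
Anchored instances have a randomized polynomial-time $O(1)$-approximation.
\end{theorem}

The proof is in Section~\ref{sec:local}. The last term of $\Phi$ controls the number of centers, since $\tau\big||T|-|T'|\big|\le\|\one_T-\one_{T'}\|_\tau$.

\subsection{Single cell case}

Let $P$ be a cell with site $p$, and $n_P=|C\cap P|$. For an integer $z\in[-n_P,|C|]$, the instance $I(P,z)$ consists of the clients and centers of $P$, together with $z$ extra clients at $p$ if $z>0$, or a pinned center of capacity $-z$ at $p$ if $z<0$. We call this center the \emph{port} and do not count it. Let $z_P$ be the total load of $S^*\cap P$ minus $n_P$.

\begin{lemma}\label{lem:cell}
In randomized polynomial time we can compute a list of solutions to each $I(P,z)$, such that some solution on the list for $I(P,z_P)$ has cost $O(c_P^*)$ and at most $|S\cap P|+O(e_P)$ centers.
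\end{lemma}
\begin{proof}
The set $S^*\cap P$ solves $I(P,z_P)$ at cost at most $c_P^*$. To see this, take the extra clients and the clients of $P$ that $S^*$ serves outside $P$. Match them with the slots of the port and the slots that $S^*$ gives to clients from outside $P$. The two numbers agree. They are at most the number of separated clients counted in $c_P^*$, and each match costs at most $R(p)/5$.

If $c_P^*=0$, there are no clients and the empty solution works. Otherwise we try all powers of two in a polynomial range of exponents, so we may assume that $\tau$ lies between half of $\tau_0c_P^*/(e_P+1)$ and this number, which is at most $\tau_0$. Apply Theorem~\ref{thm:local} with anchor $A_P$, where the port and the large centers are stations with a single free option. By Lemma~\ref{lem:anchor}, the solution above has value $O(c_P^*)$. The output therefore has cost $O(c_P^*)$, and its movable centers are at distance $O(c^*_P)=O(\tau(e_P+1))$ from $(S^*\cap P)\setminus\Lg$ in the norm $\|\cdot\|_\tau$. Including the large centers, it has at most $|S^*\cap P|+O(e_P+1)$ centers.

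Now apply closing steps for as long as possible, with only the port pinned, and list every solution obtained. If $e_P\ge1$, the first one suffices. If $e_P<1$, then $w(P)=0$. By Lemma~\ref{lem:close}, $O(1)$ steps then lead to at most $|S^*\cap P|=|S\cap P|$ centers at cost $O(c_P^*)$.
\end{proof}

\subsection{Multiple cells case}

Guess $\tau$ between half of $\tau_0\opt/E$ and this number, so that $\tau=\Theta(\opt/N)$. We build one more anchored instance. It contains the clients and centers of the sea, with the large centers as free stations and the anchor given by Lemma~\ref{lem:anchor}. Each cell $P$ is replaced by $n_P$ clients and one station, all at its site. Each listed solution $T_P$ of each $I(P,z)$ gives this station an option with
\[ \text{capacity } n_P+z\qquad\text{and fee } \cost(T_P)+\tau\,(|T_P|-|S\cap P|)^+ . \]
Take the centers of $S^*$ in the sea, the assignment induced by $S^*$, and the options of Lemma~\ref{lem:cell}. This solution has value $O(\sum_Pc_P^*+\tau\sum_Pe_P+\tau)=O(\opt)$. So Theorem~\ref{thm:local} finds a solution of value $O(\opt)$. We open its movable centers, the large centers of the sea, and the centers of the chosen solutions $T_P$.

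\paragraph{Number of centers.} The fees show that the cells use at most $O(\opt/\tau)=O(N)$ more centers in total than $S$ does. The last term of $\Phi$ and Lemma~\ref{lem:anchor} show the same for the sea. The total is at most $k+O(N)$.

\paragraph{Cost.} View all the assignments as flows and add them up. If a cell uses an option with parameter $z$, the anchored solution delivers a net amount of at most $z$ to its site, and $T_P$ withdraws a net amount of at least $z$. So the sum routes all original clients, and possibly extra supply at the sites, to open centers within capacities. Its cost is $O(\opt)$. By the triangle inequality, the optimal assignment to the open centers costs no more.

The list consists of the results for all guesses that give feasible instances. This proves Theorem~\ref{thm:pseudo}.

\section{Recovering an Integer Vector -- Proof of Theorem~\ref{thm:decode}}\label{sec:decode}

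Let $K$ be a large constant that is a perfect square, and put $\delta=K^{-2}$ and $\eta=\delta/6$. Scale $\theta$ so that $\tau$ equals an integer $L$, a large constant multiple of $|V|$. Form an unweighted graph $G$ by joining every two points $v,v'\in V$ with a new path of $\min\{\lceil\theta(v,v')\rceil,2L\}$ edges.

A \emph{flow} $f$ gives each oriented edge a real number. Its cost is $\sum_e|f_e|$, and $\partial f(v)$ is its net outflow at $v$. We write $\equiv$ for congruence modulo $1$, and $\res(a)$ for the distance from $a$ to the nearest integer. Let $\mass(\nu)=\sum_v\res(\nu(v))$.

\begin{fact}\label{fact:forest}
For any edge lengths, a flow can be replaced by one of no larger cost, with the same $\partial f$ modulo $1$, that is supported on a forest and satisfies $|f|\le1/2$.
\end{fact}

Indeed, reduce the flow modulo $1$. When flow is pushed around a cycle of the support, the reduced cost is concave until some edge becomes integral. So one of the two directions removes an edge at no loss.

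Let $x\ge0$ be edge weights and $s\ge0$ vertex weights. Call $(x,s)$ \emph{valid} if $\rho\equiv\partial f+\xi$ for some $f,\xi$ with $|f|\le x$ and $|\xi|\le s$. For $B\ge L$, let $\mathcal P_B$ be the polytope of all $(x,s',s'')\ge0$, with $s',s''$ supported on $V$, such that
\[ \textstyle\sum_ex_e+L\,s''(V)\le B\qquad\text{and}\qquad s'\text{ is $(2\eta,3L)$-light for }\theta . \]
We always write $s=s'+s''$. To \emph{separate} is to output a linear inequality that all valid pairs satisfy and $(x,s)$ violates.

\begin{lemma}\label{lem:round}
Given a point of $\mathcal P_B$, in polynomial time we can either separate, or find $y\in\Z^V$ and $\xi$ with $|\xi|\le K^2s'$ and $\|\rho-y-\xi\|_L=O(B)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:decode}]
For $B=L,2L,4L,\ldots$, run the ellipsoid method~\cite{GLS} on $\mathcal P_B$ with Lemma~\ref{lem:round} as the oracle, and return the first $y$ found.

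Fix $y^*,\xi^*$ and let $B^*=\|\rho-y^*-\xi^*\|_L$. Take an optimal plan for this norm, apply Fact~\ref{fact:forest} to it on $V$, and route it in $G$. Rounding up the lengths adds at most $|V|/2\le L$. Let $x$ be the absolute flow, $s''$ the discarded mass, and $s'=|\xi^*|$. This point is valid, and remains so when coordinates are increased. Hence for $B\ge B^*+2L$ the polytope contains a cube of valid points with inverse polynomial side, and the run must find some $y$. So we stop with $B=O(B^*+L)$. Taking $y^*$ to be the rounding of $\rho$ and $\xi^*=0$ shows that $B$ is polynomially bounded.

Finally, $\|y-y^*-(\xi^*-\xi)\|_L=O(B^*+L)$, and $\xi^*-\xi$ is $(1/2,3L)$-light. Apply Lemma~\ref{lem:light}.
\end{proof}

The rest of the section proves Lemma~\ref{lem:round}. Where balls carry little weight relative to their radius, we route the fractional parts of $\rho$ along $Kx$. The other balls have enough weight to pay for collecting what remains. We contract them, so that no weight pays at more than two scales.

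\subsection{Single scale case}

Let $H$ be a contraction of $G$ with loops deleted, and with $\rho$ and $s$ summed over each vertex. Valid pairs remain valid in $H$. Write $x(U,U')$ for the weight between two sets, $x[U]$ for the weight inside $U$, and $\bar U$ for the complement. Let $\deg(v)$ be the weighted degree and $\vol(U)=\sum_{v\in U}\deg(v)$. Call $v$ \emph{$R$-sparse} if $\vol(\ball(v,t))\le\delta(t+1)$ for all integers $0\le t\le R$. Every valid pair satisfies
\begin{equation}\label{eq:single}
\res(\rho(v))\le\deg(v)+s(v),
\end{equation}
so we may assume that ours does.

\begin{lemma}\label{lem:sparse}
Let $W$ be a set of $R$-sparse vertices of $H$, where $R\ge1$. In polynomial time we can either separate, or find a flow $g$ on the edges inside $W$ with $|g|\le Kx$ and
\[ \res\big(\rho(v)-\partial g(v)\big)\le K\,x(v,\bar W)+b(v)\quad\text{for all }v\in W,\qquad\text{where } b(v)=K^2\Big(\frac{\deg(v)}R+s(v)\Big). \]
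\end{lemma}
\begin{proof}
Reduce $\rho$ modulo $1$ to $[-1/2,1/2]$. By Hoffman's circulation theorem~\cite{Sch}, the flow exists if $|\rho(A)|\le Kx(A,\bar A)+b(A)$ for all $A\subseteq W$. Otherwise, after a change of sign if necessary, a minimum cut computation gives $A\subseteq W$ that maximizes $\rho(A)-Kx(A,\bar A)-b(A)$, with positive value. By maximality,
\[ \rho(U)-b(U)-Kx(U,\bar A)\ge-Kx(U,A\setminus U)\qquad\text{for all }U\subseteq A. \]
This is the cut condition for a flow $g$ inside $A$, with $|g|\le Kx$, such that
\begin{equation}\label{eq:sigma}
\sigma(v):=\rho(v)-\partial g(v)\ \ge\ b(v)+Kx(v,\bar A)\qquad\text{for all }v\in A .
\end{equation}
Set $\sigma=0$ outside $A$, and note that $\sigma(A)>0$. For $v\in A$ we have $\deg(v)\le\delta$, so $\sigma(v)\le1$, and so $s(v)\le\delta$ by~\eqref{eq:sigma}. Then~\eqref{eq:single} gives $\sigma(v)\le(K+2)\delta\le1/2$.

\emph{A valid inequality.} Let $U\subseteq A$ and $\lambda>0$, and put $U_0=\{v\in U:\sigma(\ball(v,6\lambda))>1/2\}$. The restriction of $\sigma$ to $U\setminus U_0$ is nonnegative and $(1/2,3\lambda)$-light in $H$, so its $\|\cdot\|_\lambda$-norm is $\lambda\,\sigma(U\setminus U_0)$. If $(x^\circ,s^\circ)$ is valid with witnesses $f,\xi$, then $\sigma\equiv\partial(f-g)+\xi$ on $U$. We bound the distance from the restriction to an integer vector by using $f-g$ on the edges inside $U$ and discarding everything else. The last bound of Lemma~\ref{lem:light} yields
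\begin{equation}\label{eq:cut}
\frac{\sigma(U\setminus U_0)}5\le\frac{x^\circ[U]+Kx[U]}\lambda+x^\circ(U,\bar U)+s^\circ(U)+Kx(U,A\setminus U)+\sigma(U_0).
\end{equation}
This is linear in $(x^\circ,s^\circ)$. We choose $U$ and $\lambda$ so that it fails at $(x^\circ,s^\circ)=(x,s)$.

\emph{The choice of scale.} For $0<t<R/3$ let $A_t=\{v\in A:\sigma(\ball(v,t))>1/2\}$, and for $t\ge R/3$ let $A_t=A$. Choose $t$ to maximize $\sigma(A_t)/t$. As no single vertex has $\sigma>1/2$, the maximum is attained at $t=R/3$ or at an integer $1\le t<R/3$. Put $h=\sigma(A_t)>0$. We claim that some $U$ with $A_t\subseteq U\subseteq A_{2t}$ satisfies
\begin{equation}\label{eq:U}
\vol(U)\le16\,\delta th\qquad\text{and}\qquad x(U,A\setminus U)\le16\,\delta h.
\end{equation}
If $t=R/3$, then $U=A$ works by~\eqref{eq:sigma}. Otherwise let $A'\subseteq A_{2t}$ consist of the vertices of $A$ within distance $t$ of $A_t$, so that $\sigma(A')\le2h$. A maximal family of disjoint balls of radius $t$ centered in $A_t$ has at most $4h$ members. The concentric balls of radius $3t$ cover $A'$, so $\vol(A')\le4h\delta(3t+1)\le16\delta th$. One of the $t+1$ distance layers of $A'$ around $A_t$ has volume at most $16\delta h$. Let $U$ be the union of the layers up to that one.

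Take $\lambda=t/(6\sqrt K)$. Then $U_0\subseteq A_{t/\sqrt K}$, so $\sigma(U_0)\le h/\sqrt K$. By~\eqref{eq:sigma}, $x(U,\bar A)+s(U)\le\sigma(U)/K\le2h/K$. Together with~\eqref{eq:U}, this makes the right side of~\eqref{eq:cut} equal to $O(h/\sqrt K)$ at $(x,s)$, with a hidden constant independent of $K$. The left side is at least $(h-h/\sqrt K)/5$. So~\eqref{eq:cut} separates for large $K$.
\end{proof}

\subsection{Multiple scales case}

Let $r_j=10^j$. Let $J$ be largest with $r_J\le\gamma L$, for a small constant $\gamma$ fixed in Claim~\ref{clm:noise}; our choice of $L$ ensures $J\ge1$. We build contractions $G=G_0,G_1,\ldots,G_J$. For $j\ge1$, the \emph{weight} of a vertex of $G_j$ is the volume of its preimage in $G_{j-1}$. For $j=0$ it is the degree. A vertex of $G_j$ is \emph{dense} if its ball of radius $r_j$ has weight at least $\delta r_j/20$.

To get $G_{j+1}$, write $r=r_j$, and group the dense vertices into \emph{classes} by joining any two at distance at most $8r$. For a class $Z$, let $v_i$ be the volume of the vertices at distance exactly $i$ from $Z$, and let $a_Z=\sum_{i\le3r}v_i$. There is an integer $t_Z\in(r,2r]$ with
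\begin{equation}\label{eq:sun}
v_{t_Z}+\cdots+v_{t_Z+m}\le(m+1)\,a_Z/r\qquad\text{for all }0\le m\le r .
\end{equation}
Otherwise we could cover $(r,2r]$ by consecutive violating intervals inside $(r,3r]$, whose total volume would exceed $a_Z$. The vertices within distance $t_Z$ of $Z$ form a \emph{block of level $j$}. The edges leaving it have weight at most $a_Z/r$. We contract each block to a \emph{new} vertex of $G_{j+1}$. The other vertices of $G_{j+1}$ are \emph{old}.

Fix a maximal set of dense vertices of $G_j$ with pairwise distances above $2r_j$. Call it the \emph{net}, and let $q_j$ be its size. There are at most $q_j$ blocks of level $j$.

\begin{claim}\label{clm:charge}
$\sum_jr_jq_j=O(B)$, and the sum of $a_Z$ over the classes of all levels $j<J$ is $O(B)$.
\end{claim}
\begin{proof}
Let $m_j$ be the weight within distance $r_j$ of the dense vertices of $G_j$. An edge that contributes to $m_j$, $j<J$, has both ends in one block of level $j$. It is then absent from $G_{j+1}$ and contributes to no $m_i$ with $i\ge j+2$. So $\sum_jm_j\le4B$. The balls of radius $r_j$ around net points are disjoint, so $r_jq_j=O(m_j)$.

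The volumes $a_Z$ of one level count disjoint sets of vertices. If the new vertex of $Z$ is dense in $G_{j+1}$, then $a_Z$ is counted in $m_{j+1}$. Otherwise $a_Z<\delta r_{j+1}/20$, and there are at most $q_j$ such classes.
\end{proof}

\begin{claim}\label{clm:sparse}
Every vertex of $G_j$ that is not dense is $r_j$-sparse.
\end{claim}
\begin{proof}
This is clear for $j=0$. Let $r=r_j$, let $v$ be a vertex of $G_{j+1}$ that is not dense, and let $t\le10r$. If $t\ge r/2$, then $\vol(\ball(v,t))<\delta r/2\le\delta t$. So let $t<r/2$. If the ball contains no new vertex, it is a ball of $G_j$ around a vertex that is not dense, and induction applies. Suppose it contains the new vertex $z$ of a class $Z$. Everything counted in $a_Z$ is within distance $3r$ of $v$ in $G_{j+1}$, so $a_Z<\delta r/2$. By~\eqref{eq:sun}, $\vol(\ball(v,t))\le\vol(\ball(z,2t))\le(2t+1)\delta/2$.
\end{proof}

For a vector $\nu$ on $G$, let $[\nu]_j$ be the least cost of a flow $f$ in $G_j$ with $\partial f\equiv\nu$, where $\nu$ is summed over each vertex of $G_j$.

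\begin{claim}\label{clm:lift}
$[\nu]_j\le[\nu]_{j+1}+O(r_j)\cdot(\mass(\nu)+q_j)$.
\end{claim}
\begin{proof}
Take an optimal flow in $G_{j+1}$ as in Fact~\ref{fact:forest}, and root its trees. The parent edges of new vertices carry at most $q_j/2$ in total. Deleting the new vertices leaves subtrees of old vertices. The flow on the parent edge of such a subtree is at most the mass of $\nu$ on it, plus $1/2$ for each new vertex directly below it. So the flow incident to new vertices totals $O(\mass(\nu)+q_j)$.

Use the same flow $f$ in $G_j$. Then $\nu-\partial f$ is integral outside the blocks, has an integer sum on each block, and has mass $O(\mass(\nu)+q_j)$. Move each fractional part to a net point of its block, over distance at most $4r_j$. The net points of a block are spanned by a tree whose links have length at most $12r_j$. A flow of at most $1/2$ per link cancels the rest.
\end{proof}

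\begin{claim}\label{clm:noise}
Let $s_j$ be the total of $s$ on the blocks of level $j$. Then $\sum_{j<J}r_js_j=O(B)$.
\end{claim}
\begin{proof}
Among the points of $V$ in these blocks, take a maximal set $Q$ with pairwise $\theta$-distances above $L$. As $s'$ is light, $s_j\le|Q|+B/L$. Delete at most $q_j$ points to get a set $Q'$ with an even number of points in each block. Then $\nu=\frac12\one_{Q'}$ has $[\nu]_{j+1}=0$, so Claims~\ref{clm:lift} and~\ref{clm:charge} give $[\nu]_0=O(\gamma L|Q'|+B)$. On the other hand, each point of $Q'$ is surrounded by $\lfloor L/2\rfloor$ cuts that must carry flow at least $1/2$, and all these cuts are disjoint. So $[\nu]_0=\Omega(L|Q'|)$. For small $\gamma$ we get $|Q'|=O(B/L)$, and so $s_j=O(q_j+B/L)$. Multiply by $r_j$ and sum.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
Regard all of $G_J$ as one block of level $J$. For each block of level $j\ge1$, let $W$ be its set of old vertices. These are vertices of $G_{j-1}$ that are not dense. By Claim~\ref{clm:sparse} we can apply Lemma~\ref{lem:sparse} with $H=G_{j-1}$ and $R=r_{j-1}$. Suppose no call separates, and let $g$ be the sum of the flows, viewed in $G$. An edge used at one level is a loop at the next, so $|g|\le Kx$.

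At level $J$, the $K^2s$ terms of Lemma~\ref{lem:sparse} can be absorbed in a vector $\xi$ on $V$ with $|\xi|\le K^2s$, by spreading each term in proportion to $s$. Put $\tilde\rho=\rho-\partial g-\xi$. Let $M_j$ be the sum of $\res(\tilde\rho(v))$ over the vertices $v$ of $G_j$ in blocks of level $j$. Let $a_j$ be the sum of $a_Z$ at level $j$. Then
\begin{align*}
M_0&=O(a_0+s_0),\\
M_j&=O\big(q_{j-1}+(a_{j-1}+a_j)/r_j+s_j\big)\qquad(0<j<J),\\
M_J&=O(q_{J-1}+B/r_J)=O(B/L).
\end{align*}
The first line follows from~\eqref{eq:single}. In the other two, each new vertex contributes at most $1/2$, and the old vertices are bounded by Lemma~\ref{lem:sparse}. Every edge leaving $W$ leaves a block of level $j$ or $j-1$. This accounts for the terms $Kx(v,\bar W)$, and for the flow that later levels put on these edges. By Claims~\ref{clm:charge} and~\ref{clm:noise}, $\sum_{j<J}r_jM_j=O(B)$.

Give each vertex of each $G_j$ a representative in its preimage, keeping the same one for old vertices. Let $\tilde\rho_j$ be $\tilde\rho$ collected at the representatives for $G_j$, and let $\nu_j=\tilde\rho_j-\tilde\rho_{j+1}$. Then $\mass(\nu_j)\le2M_j$, and $\nu_j$ sums to zero on each vertex of $G_{j+1}$. By Claim~\ref{clm:lift},
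\[ [\nu_j+\cdots+\nu_{J-1}]_j\le[\nu_{j+1}+\cdots+\nu_{J-1}]_{j+1}+O(r_j)\Big(q_j+\sum_{i=j}^{J-1}M_i\Big). \]
The $r_j$ grow geometrically, so summing gives $[\tilde\rho-\tilde\rho_J]_0=O(B)$.

The remaining vector $\tilde\rho_J$ has mass $O(B/L)$. Move its fractional parts to $V$ at cost $O(B)$ and discard them. Also discard the part of $\xi$ that is bounded by $K^2s''$. The total flow now has integral boundary at all vertices outside $V$. After reduction modulo $1$ it is therefore constant along each path of $G$, and it defines a plan on $V$ of cost $O(B)$. The integer vector left over is $y$.
\end{proof}

\section{Local Search Around an Anchor -- Proof of Theorem~\ref{thm:local}}\label{sec:local}

The algorithm starts from any feasible solution, keeps the assignment optimal, and uses two kinds of moves.
\begin{enumerate}
\item A \emph{simple move} opens at most one and closes at most one movable center, or changes one option.
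\item A \emph{pivot move} chooses a point $p$, a new set $T'$, new options, new loads within capacities that sum to the number of clients, and a partial injection from $T$ to $T'$. The clients of each center in the domain travel to its image, which may be the center itself. Then every center and station sends its excess to $p$ or draws its shortfall from $p$. The new assignment cost is estimated by the old one plus all distance travelled.
\end{enumerate}
The pivot move of best estimated value can be found up to an error $\Phi/\mathrm{poly}$; see Appendix~\ref{app:match}. We accept moves that lower $\Phi$ by an inverse polynomial fraction, so the search takes polynomial time. The analysis adds up polynomially many inequalities, and we choose the threshold so that their errors total at most $\Phi/10$. We omit these errors until the end.

\paragraph{Items.} Compare the final solution with an optimal one, marked by stars. The norm $\|\one_T-\one_A\|_\tau$ is the least cost of a matching between $T$ and a disjoint copy of $A$, where an edge costs $\theta$ and an unmatched vertex costs $\tau$. Let $m,m^*$ be these costs for $T,T^*$, and let $z,z^*$ be the assignment costs.

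The union of the two matchings splits into paths (possibly single vertices) and cycles. Let $a,a^*$ be the contributions of one component to $m,m^*$. \emph{Switching} the component adopts the centers and matching of the optimum on it. Components can be switched independently. A switch closes at most one center $i$ and opens at most one center $j$, since such centers are ends of the path, and by parity two of them are of opposite kinds. If both exist, then $\theta(i,j)\le a+a^*$.

We define \emph{items}. Each has a location, a current load $\ell$, an optimal load $\ell^*$, a \emph{gain} $g$ and a \emph{price} $\pi$.
\begin{itemize}
\item A station is an item. Switching it adopts the optimal option. Its gain is its current fee and its price is its optimal fee.
\item A center of $T\cap T^*$ is an item with $g=\pi=0$. Switching it does nothing.
\item A component is an item with $g=500a$ and $\pi=500a^*+16(a+a^*)$. Here $\ell$ is the current load of $i$ and $\ell^*$ is the optimal load of $j$, or zero if the center is absent. It is located at $i$ if $i$ exists, and otherwise at $j$ if $j$ exists.
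\item As an exception, a component with $\theta(i,j)>1/4$ gives two items. The first is at $i$, has $\ell^*=0$, and switches the component but leaves $j$ closed. The second is at $j$, has $\ell=0$, and opens $j$ unmatched. Each creates one more unmatched vertex, and $500\tau\le1/4\le a+a^*$. So we give them gains $500a$ and $0$, and prices $500a^*+a+a^*$ and $a+a^*$.
\end{itemize}
A switched item can hold any load up to $\ell^*$. Switching changes $\Phi$ by at most $\pi-g$, apart from the movement of clients between item locations. Indeed, by~\eqref{eq:mobile} the term $16(a+a^*)$ pays for carrying the clients of $i$ to $j$ and for exchanging clients at $j$ in place of $i$.

Let $\hat z$ be the cost of the optimal assignment measured to item locations. Let $\Gamma$ and $\Pi$ be the total gain and price. Then
\begin{equation}\label{eq:items}
\Phi=z+\Gamma,\qquad \hat z\le z^*+8(m+m^*),\qquad \Pi\le\Phi^*+16(m+m^*).
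\end{equation}
Call an item a \emph{source} if $\ell>\ell^*$ and a \emph{sink} if $\ell<\ell^*$. Each client gives an arc from its current item to its optimal item. Decompose the arcs into cycles and paths from sources to sinks.

\paragraph{Assignment cost.} Reassigning clients along a cycle does not lower the cost, since our assignment is optimal. For each sink, switch it and reassign along all paths that end there. This is a simple move, so it saves at most the price of the sink. Summing over cycles and sinks,
\begin{equation}\label{eq:add}
z\le\hat z+\Pi .
\end{equation}

\paragraph{Gains.} An item that is not a source can be switched alone, so it has $g\le\pi$. The paths give a transport from sources to sinks of cost at most $z+\hat z$, which we may take to be supported on a forest. Root each tree at a sink. Fix a sink $t$. A child of $t$ is \emph{strong} if it sends at least half of its surplus to $t$, and \emph{weak} otherwise. We use the following pivot moves.
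\begin{itemize}
\item With pivot $t$, switch $t$, its strong children and their children. Shift the loads as the forest does on the edges at the strong children. Routing through $t$ costs at most three times the transport on these edges.
\item Let $s_1,\ldots,s_h$ be the weak children, with flows $f_1\le\cdots\le f_h$ to $t$. With pivot $s_i$, switch $s_i$, its children and the children of $s_{i+1}$. The source $s_i$ sends its own flows to its children, and sends the remaining $f_i$ to the children of $s_{i+1}$. These receive more than $f_{i+1}\ge f_i$ from $s_{i+1}$ in the forest, so we can stay within those amounts. For $i=h$, use $t$ in place of the children of $s_{i+1}$. The routing costs at most the transport on the edges at $s_i$ and $s_{i+1}$.
\end{itemize}
Over all $t$, each source is switched exactly once and each sink at most four times, and the cost of each edge is counted at most three times. No move is improving. Adding the inequalities $g\le\pi$ for the items that are not sources, we get
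\begin{equation}\label{eq:drop}
\Gamma\le5\Pi+3(z+\hat z).
\end{equation}

\paragraph{Putting things together.} By~\eqref{eq:items}--\eqref{eq:drop}, and restoring the errors,
\[ \Phi\le7\hat z+9\Pi+\Phi/10\le O(\Phi^*)+200m+\Phi/10 . \]
Since $500m\le\Phi$, we conclude that $\Phi=O(\Phi^*)$. This proves Theorem~\ref{thm:local}.

\appendix

\section{Proof of Lemma~\ref{lem:close}}\label{app:close}

Let $D=|T|-|T'|\ge1$ and $F=\move(T,T')<\infty$. We show that some closing step has price at most $6F/D$. Appendix~\ref{app:match} finds a step within a factor $2$ of the cheapest.

Let $X=T\setminus T'$ and $Y=T'\setminus T$. By the triangle inequality and cycle cancelling, there is an optimal integral transport in which the centers of $T\cap T'$ keep their own clients and the flow out of $X$ is supported on a forest. For each unit that $x\in X$ sends to $T\cap T'$, we say that $x$ owns a free \emph{slot}, reached by a \emph{route} of the corresponding length. We consider only the forest induced on $X\cup Y$. Only centers of $X$ will be closed or swapped, so pinned centers are safe.

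\paragraph{Step 1: a cheap piece.} A \emph{piece} is a set $X'\subseteq X$ that forms a tree with its neighbors in $Y$, each of which has exactly two neighbors in $X'$. We claim that there are at least $D/2$ disjoint pieces, where $D=|X|-|Y|$.

We use induction, and never change the neighborhood of a remaining vertex of $X$. If some $y\in Y$ has degree at most one, delete it and its neighbor. This does not decrease $|X|-|Y|$. If all vertices of $Y$ have degree two, each component is a piece and contributes one to $|X|-|Y|$. Otherwise, root the trees in $X$ and take a lowest $y\in Y$ with at least two children. The subtrees of two of its children, joined through $y$, form a piece. Deleting these two subtrees lowers $|X|-|Y|$ by two. This proves the claim.

So some piece has outgoing transport, including the routes to its slots, of cost $F'\le2F/D$.

\paragraph{Step 2: shrinking the piece.} While the tree of the piece has an edge, take an edge $(x,y)$ of least flow $a$. Let $Q$ be the side that contains $y$, rooted at $y$. We use $Q$ to create $a$ new slots for $x$, by passing requests down $Q$, starting with a request for $a$ slots at $y$.

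Suppose $y'\in Y$ receives a request for $a'\le a$ slots, where $a'$ is at most the flow on the edge by which it arrives. Let $x'$ be the child of $y'$, and $f\ge a$ the flow on $(x',y')$. Note that $u_{y'}\ge f+a'$.
\begin{itemize}
\item If $\ell_{x'}-f\ge a'$, forward the whole request to $x'$.
\item Otherwise $\ell_{x'}<f+a'\le\min\{2f,u_{y'}\}$. Swap $x'$ for $y'$, at price at most $2f\,d(x',y')$. This leaves at least $f+a'-\ell_{x'}$ free slots at $y'$. Forward the remaining $\ell_{x'}-f$ requests to $x'$.
\end{itemize}
In both cases $x'$ receives at most $\min\{a',\ell_{x'}-f\}$ requests. It splits them among its own slots and its child edges, without exceeding the flow on any edge.

At the end $x$ has $a$ new slots, whose routes follow the requests and then the old routes. Each edge of $Q$, and the edge $(x,y)$, lies on at most as many routes as it has flow. Delete $Q$ and repeat with the remaining tree.

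Eventually one center $p\in X$ remains, and it owns $\ell_p$ distinct slots. Close it and send its clients along the routes. Each edge is processed once, so the routes cost at most $F'$ and the swaps at most $2F'$. The price is at most $3F'\le6F/D$. \qed

\section{Miscellaneous proofs}

\subsection{Proof of Lemma~\ref{lem:light}}\label{app:light}

Fix an integral optimal plan for $\|w\|_r^+$. It moves some positive units from a point $a$ to a point $b$, and discards the others. Locate the cost of each positive unit at its starting point, and let $t(v)$ be the cost located in $\ball(v,3r)$. By complementary slackness, a feasible $\psi$ is optimal exactly when $\psi(a)-\psi(b)=\theta(a,b)$ for moved units, $\psi=r$ at discarded units, and $\psi=0$ where negative mass is left over. Take an optimal $\psi$ of least sum. We claim that $\psi\le t$.

Draw an \emph{ascending} arc $v\to v'$ if $\psi(v')=\psi(v)+\theta(v,v')$, and a \emph{descending} arc $a\to b$ for each moved unit. From any $v$, a simple path leads to a zero of $\psi$ or to a discarded unit. Otherwise we could lower $\psi$ slightly on all points reachable from $v$ and keep it optimal.

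The claim is trivial if $t(v)\ge r$, so let $t(v)<r$. As long as the arcs of the path start in $\ball(v,3r)$, their total descent is at most $t(v)<r$. Their total ascent is then less than $2r$, so their total length is less than $3r$. The path therefore never leaves the ball. It cannot end at a discarded unit, since $t(v)<r$. So it ends at a zero, and $\psi(v)\le t(v)$.

By lightness, $\langle\psi,\xi\rangle\le\sum_v|\xi(v)|\,t(v)\le\frac12\|w\|_r^+$. Hence $\|w-\xi\|_r^+\ge\langle\psi,w-\xi\rangle\ge\frac12\|w\|_r^+$. The other two bounds follow from~\eqref{eq:norms} and the triangle inequality. \qed

\subsection{Finding closing steps and pivot moves}\label{app:match}

Both tasks are bipartite matching problems in which each edge has a cost and a load, and the total load is prescribed. Some vertices may stay unmatched, at a given cost and load. We model this by giving every vertex a private dummy neighbor and joining all dummies on opposite sides by free edges.

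\paragraph{Closing steps.} Try every $p$. Each $i\in T\setminus\{p\}$ must be matched to a copy of itself or, if it is not pinned, to some $j\notin T$. Unused right vertices are free. For each $0\le z\le u_j-\ell_i$ there is an edge $(i,j)$ of load $z$ and cost $\ell_i\,d(i,j)+z\,d(p,j)$, where $j=i$ is allowed. The total load must be $\ell_p$. Guess the largest edge cost $c$ in an optimal matching, delete costlier edges, and if $c>0$ round costs down to multiples of $c/n$. Fact~\ref{fact:exact} then gives a factor $2$.

\paragraph{Pivot moves.} Try every $p$. The left side contains $T$ and a vertex $j^{\rm out}$ for each movable center $j$. The right side contains $A$ and the vertices $j^{\rm in}$. The following choices are available, for each $0\le z\le u_j$.
\begin{itemize}
\item A free edge $j^{\rm in}j^{\rm out}$ means that $j$ is closed.
\item An edge $i\,j^{\rm in}$ has load $z$ and cost $\ell_i\,d(i,j)+|z-\ell_i|\,d(j,p)$.
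\item An unmatched $j^{\rm in}$ has load $z$ and cost $z\,d(j,p)$. An unmatched $i\in T$ costs $\ell_i\,d(i,p)$.
\item An edge from $j^{\rm out}$ to $a\in A$ costs $500\,\theta(j,a)$. An unmatched $j^{\rm out}$ or $a$ costs $500\tau$.
\end{itemize}
Each station is a separate bundle of parallel edges, one for each option and load. Such an edge costs the fee, plus the change of load times the distance to $p$. The total load must be the number of clients. Matchings correspond to pivot moves, and their cost plus the old assignment cost is the estimated value. Delete choices that cost more than $\Phi$, round the others to multiples of $\Phi/\mathrm{poly}$, and apply Fact~\ref{fact:exact}.

\end{document}
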